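\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\CL}{C_{\mathrm{Lott}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\begin{document}
\title{B\"ar's inequality on surfaces of arbitrary genus}
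\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on any closed oriented Riemannian surface of genus $\ga$ the smallest
eigenvalues of the squared Dirac operators, summed over all spin structures, are at least
$2^\ga\cdot4\pi/\Area$. The constant is optimal in every genus. For $\ga=0$ this is B\"ar's
inequality.

The estimate comes from an explicit lower bound for each single spin structure in terms of
theta constants. This bound is conformally invariant, contains no curvature term, and is
positive whenever there are no harmonic spinors. It is optimal on doubles of planar domains.

We also show that every Riemann surface has a spin structure whose Lott constant is at least
$\pi/(3\ga+1)$.
\end{abstract}

{\bf Mathematics Subject Classification:} Primary 53C27; Secondary 58J50, 58J52, 14H42, 82B20.

\section{Introduction}

The smallest eigenvalue $\mu_1$ of the square of the Dirac operator $D$ on a compact spin
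manifold matters both in physics and in geometry. It determines the least energy of a
stationary fermion, and on a surface in Euclidean space it bounds the Willmore functional from
below \cite{Bar98}. The classical estimates for $\mu_1$ rest on the
Schr\"odinger--Lichnerowicz formula. They need positive curvature, and they cannot tell one
spin structure from another.

On the 2-sphere no curvature assumption is needed. B\"ar \cite{Bar92} proved
\begin{equation}\label{baer}
  \mu_1\,\Area\ge4\pi
\end{equation}
for every metric, with equality exactly for round metrics. In positive genus \eqref{baer} fails,
and $\mu_1$ depends strongly on the spin structure $\si$. Lott \cite{Lott} showed that
\[
  \CL([g],\si):=\inf_{\tilde g\in[g]}\mu_1(\tilde g,\si)\,\Area_{\tilde g}
\]
is positive if there are no harmonic spinors, but his proof gives no value.

Ammann \cite{Am01} raised the problem of finding explicit bounds that see the spin structure.
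He obtained such a bound on tori whose curvature has $L^1$-norm less than $4\pi$. Ammann and
B\"ar \cite{AB} removed the curvature assumption. For genus $\ga$ and Arf invariant $1$ they
proved
\begin{equation}\label{ab}
  \sqrt{\mu_1}\ge\frac{2\sqrt\pi}{(2\ga+1)\sqrt{\Area}}-\frac1{\delta(M)},
\end{equation}
where $\delta(M)$ is the spin-cut-diameter. The right hand side is not conformally invariant,
and it can be negative although there are no harmonic spinors.

In this article we give an explicit lower bound for Lott's constant on all closed surfaces:
\begin{equation}\label{intro}
  \mu_1(g,\si)\,\Area_g\ \ge\ 4\pi\,\frac{2^\ga\,|\theta[\si]|^4}{\sum_{\si'}|\theta[\si']|^4}.
\end{equation}
Here $\theta[\si]$ is the theta constant of $\si$, which vanishes exactly when there are
harmonic spinors. If we sum \eqref{intro} over $\si$, the conformal structure drops out and we
get
\[
  \sum_\si\mu_1(g,\si)\,\Area_g\ge2^\ga\cdot4\pi .
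\]
This extends \eqref{baer} to every genus, with the best possible constant. The main step in the
proof is an inequality for determinants of Dirac operators twisted by $\SU(2)$-connections
(Theorem~\ref{detineq}). We obtain it from the double dimer model.

The results are stated in section~\ref{results}. Section~\ref{overview} explains the method and
the origin of its ingredients. Sections~\ref{spinors} to \ref{proofs} contain the proofs, and
section~\ref{willmore} gives a consequence for the Willmore functional.

We close the introduction with some related work. One always has $\CL\le4\pi$ \cite{AGHM}, and
if $0<\CL<4\pi$, then the infimum is attained by a metric with conical singularities
\cite{Am09}. The supremum of $\CL$ over all conformal classes was computed in \cite{AH}.
Karpukhin, M\'etras and Polterovich \cite{KMP} determined the infimum on sufficiently long tori,
and Martynyuk \cite{Mar} solved the corresponding problem for all eigenvalues on the sphere.
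Bounds in terms of the multiplicity of an eigenvalue follow from the Pl\"ucker formula of
\cite{FLPP}.

\section{Main results}\label{results}

Let $M$ be a closed connected oriented surface of genus $\ga$ with a Riemannian metric $g$. It
has $4^\ga$ spin structures. For each of them let $\mu_1(g,\si)\ge0$ be the smallest eigenvalue
of $D^2$.

\begin{theorem}\label{sum}
Every metric $g$ on $M$ satisfies
\[
  \sum_\si\mu_1(g,\si)\,\Area_g\ \ge\ 2^\ga\cdot4\pi .
\]
The constant is optimal for every $\ga$. Equality holds if and only if $(M,g)$ is a round sphere.
\end{theorem}

Choose a symplectic basis of $H_1(M,\Z)$ and let $\tau$ be the period matrix of $(M,[g])$.
Spin structures then correspond to characteristics $[a,b]$ with $a,b\in\{0,1\}^\ga$, and we put
\[
  \theta[\si]:=\sum_{n\in\Z^\ga+a/2}e^{\pi i\,n^t\tau n+\pi i\,n^tb},\qquad
  \rho(\si):=\frac{2^\ga\,|\theta[\si]|^4}{\sum_{\si'}|\theta[\si']|^4}.
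\]
For $\ga=0$ we set $\rho=1$. The number $\rho(\si)$ depends only on $[g]$ and $\si$, and it
lies in $[0,1]$ (see Proposition~\ref{thetamap}). By Riemann's vanishing theorem it is zero if
and only if $\si$ has harmonic spinors.

\begin{theorem}\label{single}
For every metric $g$ and every spin structure $\si$ on $M$,
\[
  \mu_1(g,\si)\,\Area_g\ \ge\ 4\pi\rho(\si).
\]
The inequality is strict if $\ga\ge1$ and $\rho(\si)>0$.
\end{theorem}

Thus $4\pi\rho\le\CL\le4\pi$. In every genus there are surfaces on which these two bounds agree.

\begin{corollary}\label{double}
Let $\ga\ge1$, let $\tau$ be purely imaginary, and let $\si_0$ have characteristic $[0,0]$. Then
$\CL([g],\si_0)=4\pi$, and no metric attains the infimum. This applies to the double of every
planar domain bounded by $\ga+1$ disjoint circles.
\end{corollary}

\begin{remark}
The bound can be written with the $L^2$-norm on cohomology, which also appears in the estimates
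of \cite{Am01}. Let $q_\si$ be the quadratic form of the spin structure \cite{AB}, carried to
$H^1(M,\Z)$ by Poincar\'e duality. Poisson summation (compare \cite{AMV}) gives
\[
  \rho(\si)=2^{-\ga}\left(\frac{\sum_\alpha(-1)^{q_\si(\alpha)}\,e^{-\pi\|\alpha\|_{L^2}^2/2}}
  {\sum_\alpha e^{-\pi\|\alpha\|_{L^2}^2}}\right)^{2},\qquad \alpha\in H^1(M,\Z).
\]
We will not use this formula.
\end{remark}

The average of $\rho$ over all spin structures is $2^{-\ga}$. For large genus the next theorem
gives a much larger gap for a suitable spin structure. We regard $2^{-\ga}\rho$ as a
probability measure on the set of spin structures.

\begin{theorem}\label{poly}
Fix a conformal class on $M$ and let $0<c\le1$. The spin structures with
$\CL<c\pi/(3\ga+1)$ have probability at most $c^2/2$. In particular, there is a spin structure
$\si$ such that all metrics $g$ in the class satisfy
\[
  \mu_1(g,\si)\,\Area_g\ \ge\ \frac{\pi}{3\ga+1}.
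\]
\end{theorem}

\begin{example}
A closed hyperbolic surface has area $4\pi(\ga-1)$. Whatever its systole, it therefore has a
spin structure for which $D$ has no spectrum in the interval $|\lambda|<1/(\sqrt{12}\,\ga)$.
\end{example}

These theorems do not give the value of $\CL$ in every spin-conformal class. On long tori, for
instance, Theorem~\ref{single} is weaker than the exact result of \cite{KMP}. We also do not
know whether $\pi/(3\ga+1)$ can be replaced by a constant independent of $\ga$.

\section{Overview}\label{overview}

For $\ga=0$ everything follows from B\"ar's theorem, so from now on $\ga\ge1$. The proof has
four steps.
\begin{enumerate}[(a)]
\item An eigenspinor yields a traceless matrix valued $(0,1)$-form $\beta$ such that
$\db+\beta$ has a kernel and $\|\beta\|^2\le\mu_1\Area/4\pi$ (section~\ref{spinors}).
\item Quillen's determinant, as a function on the Jacobian, gives a holomorphic map
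$\beta\mapsto s(\beta)$ into the space of second order theta functions
(section~\ref{determinants}).
\item We show $\|s(\beta)\|^2\le e^{\|\beta\|^2}$. A discrete version is proved in
section~\ref{dimers}, and we pass to the limit in sections~\ref{green} and \ref{inequality}.
\item A boundary Schwarz lemma for the curve $z\mapsto s(z\beta)$ gives the eigenvalue estimate
(section~\ref{proofs}).
\end{enumerate}

Several ingredients are known. For an eigenspinor of constant length, the line $\db+z\beta$
comes from the associated family of a harmonic map \cite{Hit,FLPP}. The map $s$ is the theta map
for bundles of rank two \cite{BNR}. The expansion of a twisted Kasteleyn determinant into loops
is due to Kenyon \cite{Ken14}, and Lemma~\ref{signs} is a variant of Kasteleyn's sign rule on
surfaces \cite{CR}. Our passage to the limit follows the variational method of Kenyon
\cite{Ken00,Ken14} and Dub\'edat \cite{Dub}; Basok \cite{Bas} treats line bundles in higher
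genus. The expectation that gauge fields decrease spinor determinants goes back to \cite{HSS}.
To our knowledge, inequality (c) on closed surfaces and its use for eigenvalues are new.

\section{Spinors and Cauchy--Riemann operators}\label{spinors}

A spin structure $\si$ is the same as a holomorphic square root $S_\si$ of the canonical bundle
\cite{At}. Write $g=e^{2u}|dz|^2$ locally, and write a spinor as
$\psi=(f_1\sqrt{dz},\bar f_2\sqrt{d\bar z})$. Then $f=(f_1,f_2)$ is a section of
$S_\si\otimes\C^2$, and $D\psi=\lambda\psi$ becomes
\begin{equation}\label{dirac}
  \partial_{\bar z}f=\tfrac\lambda2\,e^u\,jf,\qquad j(f_1,f_2):=(-\bar f_2,\bar f_1),
\end{equation}
see \cite[section 2]{KMP}. The antilinear isometry $j$ commutes with $\SU(2)$, and $jf\perp f$.

For a matrix valued form $\beta=\alpha\,d\bar z$ we use the conformally invariant norm
\[
  \|\beta\|^2:=\frac1\pi\int_M\tr(\alpha\alpha^*)\,dx\,dy .
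\]
Let $\cB$ be the space of smooth $(0,1)$-forms with values in $\mathfrak{sl}_2(\C)$. We identify
$\beta\in\cB$ with the $\SU(2)$-connection $d+A$, where
\[
  A=\alpha\,d\bar z-\alpha^*dz=\alpha\,d\bar z+j\alpha j^{-1}dz .
\]
We fix a holomorphic 1-form $\omega\ne0$ with zero set $Z$. Let $\cB_Z\subset\cB$ consist of the
forms that vanish near $Z$.

\begin{lemma}\label{beta}
Assume $t:=\mu_1(g,\si)\Area_g/4\pi>0$. Then there is a bounded traceless form $\beta$ with
$\|\beta\|^2\le t$, and there are $\beta_n\in\cB_Z$ with $\beta_n\to\beta$ in $L^4$, such that
each operator $\db+\beta_n$ on $S_\si\otimes\C^2$ has a non-trivial kernel.
\end{lemma}

\begin{proof}
Let $f\ne0$ solve \eqref{dirac} with $\lambda^2=\mu_1$. Put
\[
  \beta:=-\frac\lambda2\,e^u\,\frac{(jf)f^*}{|f|^2}\,d\bar z
\]
where $f\ne0$, and $\beta:=0$ elsewhere. This form is globally defined, bounded and traceless.
We have $(\db+\beta)f=0$ and $\|\beta\|^2\le\lambda^2\Area_g/4\pi$.

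Choose $\beta_n'\in\cB_Z$ with $\beta'_n\to\beta$ in $L^4$. As $\mu_1>0$, the operator
$\db:W^{1,4}\to L^4$ is invertible, and $W^{1,4}$ embeds compactly into $C^0$. So the operators
$-\beta_n'\db^{-1}$ on $L^4$ are compact and converge in norm to $-\beta\db^{-1}$. The limit has
the eigenvalue $1$. Hence they have eigenvalues $\lambda_n\to1$, and we take
$\beta_n:=\beta_n'/\lambda_n$.
\end{proof}

Connections can be twisted by classes $\ep\in H^1(M,\Z_2)$. Choose a closed real 1-form $\nu$
with $\exp(i\int_\ell\nu)=\ep(\ell)\in\{\pm1\}$ for all loops $\ell$. The gauge transformation
$\mathrm{diag}(\exp(2i\int\nu),1)$ turns $d+A+i\nu$ into an $\SU(2)$-connection $d+A^\ep$. Its
holonomy along $\ell$ is conjugate to $\ep(\ell)$ times that of $A$. If $A$ vanishes near a
finite set, we choose $\nu$ to vanish there too, and then so does $A^\ep$.

\section{Determinants and theta functions}\label{determinants}

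For a Cauchy--Riemann operator $\db$ of index zero on a Hermitian bundle over $(M,g)$, let
$\Det(\db)$ be the zeta-regularized determinant of $\db^*\db$. It is zero if $\db$ has a kernel,
and it is invariant under unitary gauge transformations.

\begin{theorem}[Quillen \cite{Qui}]\label{quillen}\
\begin{enumerate}[(a)]
\item Fix an operator $\db_0$ of index zero. There is a function $F$ on the space of
endomorphism valued $(0,1)$-forms, holomorphic on finite dimensional subspaces, such that
\[
  \Det(\db_0+\beta)=e^{-\|\beta\|^2}|F(\beta)|^2 .
\]
It represents the canonical section of the determinant line bundle in a holomorphic
trivialization.
\item Let $L$ be a Hermitian holomorphic line bundle of degree $\ga-1$. Let
$\beta_s=\alpha_s\,d\bar z$ be a smooth path in $\cB$ along which $\db+\beta_s$ is invertible on
$L\otimes\C^2$. In a holomorphic chart and a holomorphic trivialization of $L$, let $G(z,w)$ be
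the kernel of the inverse. Let $T(z,w)$ be the parallel transport of $A_s$ along the segment
from $w$ to $z$, and put
\[
  R(w):=\lim_{z\to w}\Big(G(z,w)-\frac{T(z,w)}{\pi(z-w)}\Big).
\]
Then
\[
  \frac d{ds}\log\Det(\db+\beta_s)=2\re\int_M\tr(\dot\alpha_sR)\,dx\,dy .
\]
\end{enumerate}
\end{theorem}

Quillen's parametrix in (b) also involves the metrics on $M$ and $L$. This changes $R$ only by
a multiple of the identity, which does not contribute because $\dot\alpha_s$ is traceless.

Fix one square root $S$ of the canonical bundle. Let $\cH$ be the space of antiholomorphic
1-forms. Let $\Lambda\subset\cH$ be the lattice of $(0,1)$-parts of harmonic forms with periods
in $2\pi i\Z$. The operators $\db_S+a$, $a\in\cH/\Lambda$, represent all line bundles of degree
$\ga-1$, and the half periods represent the spin structures. We denote a half period by $\si$
or $\ep$, according to whether we think of a spin structure or of a class in $H^1(M,\Z_2)$.

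By Theorem~\ref{quillen}\,(a) we have $\Det(\db_S+a)=e^{-\|a\|^2}|\vartheta(a)|^2$ with an
entire function $\vartheta$. The left hand side is $\Lambda$-periodic. So $\vartheta$ is a theta
function for the principal polarization, and it vanishes on the theta divisor. This gives the
well-known formula \cite{AMV}
\begin{equation}\label{boson}
  \Det(\db_S+\si)=c_g\,|\theta[\si]|^2,
\end{equation}
with $c_g>0$ independent of $\si$.

For $\beta\in\cB$ and $a\in\cH$, let $\Det(\beta,a)$ be the determinant of $\db_S+\beta+a$ on
$S\otimes\C^2$. Gauge invariance gives $\Det(\beta^\ep,a)=\Det(\beta,a+\ep)$.

\begin{proposition}\label{thetamap}
There are a Hermitian vector space $V$ of dimension $2^\ga$, a map $s:\cB\to V$ which is
holomorphic on finite dimensional subspaces, and unit vectors $v_a\in V$, $a\in\cH$, with the
following properties.
\begin{enumerate}[(a)]
\item $\langle s(\beta),v_a\rangle=0$ if and only if $\db_S+\beta+a$ has a non-trivial kernel.
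\item $\|s(0)\|=1$, and the differential of $s$ at $0$ vanishes.
\item $\sum_\si|\langle f,v_\si\rangle|^2=2^\ga\|f\|^2$ for all $f\in V$, and
$|\langle s(0),v_\si\rangle|^2=\rho(\si)$.
\item For all $a$ and $\beta$,
\[
  \sum_\ep\Det(\beta,a+\ep)=e^{-\|\beta\|^2}\|s(\beta)\|^2\sum_\ep\Det(0,a+\ep).
\]
\item There are subspaces $V_k\subset V$ with $\dim V_k\le(3\ga+1)^k$ such that, for every
$\beta\in\cB$, the $k$-th Taylor coefficient of $z\mapsto s(z\beta)$ at $0$ lies in $V_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
As $\beta$ is traceless, Theorem~\ref{quillen}\,(a) gives
\[
  \Det(\beta,a)=e^{-\|\beta\|^2-2\|a\|^2}|F(\beta,a)|^2,
\]
and we may assume $F(0,a)=\vartheta(a)^2$. Let $l\in\Lambda$. By periodicity the holomorphic
functions $F(\beta,a+l)$ and $e^{2\langle a,l\rangle+\|l\|^2}F(\beta,a)$ have the same modulus.
So they differ by a constant factor, which can be read off at $\beta=0$. Hence $F(\beta,\cdot)$
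lies in the space $V$ of entire functions with the same factor of automorphy as $\vartheta^2$.
We give $V$ the norm $\|f\|^2=\int_{\cH/\Lambda}e^{-2\|a\|^2}|f(a)|^2\,da$ and put
$s(\beta):=F(\beta,\cdot)/\|\vartheta^2\|$.

Define $k_a\in V$ by $\langle f,k_a\rangle=e^{-\|a\|^2}f(a)$. We use three classical facts about
second order theta functions \cite[chapters 3, 4 and 6]{BL}. The dimension of $V$ is $2^\ga$.
The functions in $V$ have no common zero, so we can put $v_a:=k_a/\|k_a\|$. The translations by
half periods define an irreducible projective unitary representation on $V$, in which $\ep$ maps
$k_a$ to $k_{a+\ep}$ up to a phase.

Statement (a) is now clear. Schur's orthogonality relations give
\[
  \sum_\ep|\langle f,k_{a+\ep}\rangle|^2=2^\ga\,\|f\|^2\,\|k_a\|^2 .
\]
This implies (d) and the first part of (c). By \eqref{boson} the numbers
$|\langle s(0),v_\si\rangle|^2$ are proportional to $|\theta[\si]|^4$. Their sum is $2^\ga$, so
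they are equal to $\rho(\si)$.

For constant $U\in\SU(2)$ the functions $F(U\beta U^{-1},a)$ and $F(\beta,a)$ have the same
modulus and agree at $\beta=0$. Hence they are equal. The average of $U\beta U^{-1}$ over
$\SU(2)$ is zero, and (b) follows.

For (e), let $V_k$ be the span of the partial derivatives of order at most $k$ at $0$ of the
restriction of $s$ to $\cH\otimes\mathfrak{sl}_2(\C)\cong\C^{3\ga}$. Then
$\dim V_k\le\binom{3\ga+k}k\le(3\ga+1)^k$. Consider the map
\[
  (\zeta,\kappa)\mapsto e^{-\zeta}\,\db e^\zeta+e^{-\zeta}\kappa\, e^\zeta ,
\]
where $\zeta:M\to\mathfrak{sl}_2(\C)$ has mean zero and $\kappa\in\cH\otimes\mathfrak{sl}_2(\C)$.
Its differential at $0$ is $\db\zeta+\kappa$, which is an isomorphism between H\"older spaces by
Hodge theory. So for small $z$ the operator $\db+z\beta$ is conjugate to $\db+\kappa(z)$, where
$\kappa(z)$ is holomorphic in $z$ and $\kappa(0)=0$. The same gauge transformation conjugates the
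families $\db_S+z\beta+a$ and $\db_S+\kappa(z)+a$. Hence $s(z\beta)$ and $s(\kappa(z))$ have the
same divisor on $\cH/\Lambda$. It follows that $s(z\beta)=c(z)\,s(\kappa(z))$ with a holomorphic
scalar function $c$. The chain rule gives (e).
\end{proof}

\section{Double dimers on square-tiled surfaces}\label{dimers}

In this section and the next one we assume that $M$ is glued by translations from finitely many
unit squares and that $\omega=dz$. We fix a set $P\subset M\setminus Z$ of $\ga-1$ points with
rational coordinates. Let $h=1/2n$, where $n$ is a large multiple of their denominators.

Subdivide $M$ into squares of side $2h$. Their corners and centres will be called \emph{black}
vertices, and the midpoints of their sides \emph{white} vertices. The points of $Z\cup P$ are
corners. Joining vertices at distance $h$ gives a bipartite graph $\Gamma_h$ whose faces are
squares of side $h$. A white vertex $w$ has the four neighbours $b=w+\xi h$, $\xi^4=1$. Put
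$\eta=1$ on corners and on midpoints of horizontal sides, and $\eta=-1$ on all other vertices.
Then $\eta(w)\eta(b)=\xi^2$.

There are $-\chi(M)=2\ga-2$ more white than black vertices. For each $p\in P$ we \emph{delete}
the two white vertices $p+h$ and $p+ih$. Note that they lie on a common face.

Let $A$ be an $\SU(2)$-connection with parallel transport $T$. For a $\C^2$-valued function $x$
on the black vertices and an undeleted white vertex $w$ we define
\[
  (K_Ax)(w):=\sum_{\xi^4=1}\xi\;T(w,w+\xi h)\,x(w+\xi h).
\]
Thus $K_A$ is a square matrix. The alternating product of the four coefficients $\xi$ around a
face is $-1$. If we multiply all rows and columns with $\eta=-1$ by $i$, the coefficients $\xi$
become signs, and the product of the four signs around each face is $-1$. Let $\cD_h(A)$ be the
determinant of the resulting matrix of $2\times2$ blocks.

A \emph{matching} is a set of edges that covers each undeleted vertex exactly once and avoids
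the deleted ones. The determinant of the scalar matrix of signs is a sum over matchings $m$. We
denote the term of $m$ by $\mathrm{sgn}(m)=\pm1$. The superposition $m_1+m_2$ of two matchings
consists of doubled edges and disjoint simple loops. It has a class in $H_1(M,\Z_2)$.

\begin{lemma}\label{signs}
If the class of $m_1+m_2$ vanishes, then $\mathrm{sgn}(m_1)=\mathrm{sgn}(m_2)$.
\end{lemma}

\begin{proof}
Suppose there are $c$ loops with $e$ edges in total. They bound a compact subsurface $\Omega$
made of $f$ faces. Let $v$ be the number of interior vertices of $\Omega$. The undeleted ones are
matched among themselves by $m_1$. The deleted ones occur in pairs, because the two vertices of
a pair share a face and lie on no loop. So $v$ is even. As $\Omega$ is orientable,
\[
  c\equiv\chi(\Omega)=(v+e)-\frac{4f+e}2+f\equiv f+\frac e2\pmod 2 .
\]
The product of the signs on the loops is $(-1)^f$. The permutations defined by $m_1$ and $m_2$
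have relative sign $(-1)^{e/2-c}$. The product of these two numbers is $1$.
\end{proof}

\begin{proposition}\label{discrete}
The numbers $\cD_h(A)$ are real, and
\[
  \Big|\sum_\ep\cD_h(A^\ep)\Big|\le\sum_\ep\cD_h(0^\ep).
\]
\end{proposition}

\begin{proof}
We first recall Kenyon's loop expansion \cite{Ken14}. Split $\cD_h(A)$ into its homogeneous parts
with respect to the blocks $T(w,b)$. Each vertex has total degree two. So the parts are indexed by
configurations $\cL$ of doubled edges and disjoint loops, and each part factors over the
components of $\cL$.

A doubled edge contributes $\det T=1$. The factor of a loop is linear in each of its blocks and
invariant under $\mathrm{SL}_2$ gauge transformations. After gauging all blocks but one to the
identity, it is a linear, conjugation invariant function of the holonomy. Hence it is a multiple
of the trace. The constants are found by setting $A=0$, where $\cD_h$ is the square of the
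scalar determinant. This gives
\[
  \cD_h(A)=\sum_{m_1,m_2}\mathrm{sgn}(m_1)\,\mathrm{sgn}(m_2)
  \prod_{\text{loops }\ell\text{ of }m_1+m_2}\tfrac12\tr\mathrm{hol}_A(\ell).
\]
Passing from $A$ to $A^\ep$ multiplies each term by the value of $\ep$ on the class of
$m_1+m_2$. In the sum over $\ep$ only the pairs of class zero remain. By Lemma~\ref{signs},
\[
  \sum_\ep\cD_h(A^\ep)=4^\ga\sum_{[m_1+m_2]=0}\ \prod_\ell\tfrac12\tr\mathrm{hol}_A(\ell).
\]
Every factor lies in $[-1,1]$ and equals $1$ for $A=0$.
\end{proof}

\section{Controlling the discrete Green function}\label{green}

Choose $a_P\in\cH$ such that $\db_S+a_P$ represents $\mathcal O(P)$, and put
$\Phi(A):=\Det(\beta,a_P)$. Then $\Phi(A)\neq0$ means that $(\db+\beta)f=0$ has no non-zero
$\C^2$-valued solution with at most simple poles on $P$. The goal of this section is the
following result.

\begin{proposition}\label{limit}
Let $A_0$ and $A_1$ vanish near $Z\cup P$, and assume $\Phi(A_0)\ne0\ne\Phi(A_1)$. Then
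$\cD_h(A_0)\ne0$ for small $h$, and
\[
  \lim_{h\to0}\frac{\cD_h(A_1)}{\cD_h(A_0)}=\frac{\Phi(A_1)}{\Phi(A_0)}.
\]
\end{proposition}

On the complex line through $\beta_0$ and $\beta_1$ the zeros of $\Phi$ are isolated. So we can
join $A_0$ to $A_1$ by a smooth path $\cK=\{A_s\}$ in this line on which $\Phi\neq0$. Fix a small
$r>0$ such that the flat discs $B_{4r}(q)$, $q\in Z\cup P$, are disjoint and all $A\in\cK$ vanish
on them. Let $M_r$ be the complement of the discs $B_r(q)$, and define $M_{3r}$ etc.\ in the same
way.

Let $K$ be the untwisted operator on the full planar grid of mesh $h$. On finitely supported
functions it has a two-sided inverse with kernel $C$, and \cite[Theorem 11]{Ken00}
\begin{equation}\label{coupling}
  C(b,w)=\frac h{2\pi}\Big(\frac1{b-w}+\frac{\eta(b)\eta(w)}{\bar b-\bar w}\Big)
  +O\Big(\frac{h^2}{|b-w|^2}\Big).
\end{equation}
Suppose that $x$ is supported in a fixed disc and $|Kx|\le h$. Inserting \eqref{coupling} into
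$x=CKx$ and summing gives
\begin{equation}\label{holder}
  |x(b)|\le\mathrm{const},\qquad
  |x(b)-x(b')|\le\mathrm{const}\,|b-b'|^{1/2}\quad\text{if }\eta(b)=\eta(b').
\end{equation}
Here the error terms in \eqref{coupling} contribute $O(h\log\frac1h)$.

\begin{lemma}\label{compact}
Consider a sequence $h\to0$, connections $A_h\to A$ in $\cK$, and solutions of
$K_{A_h}x_h=h\,y_h$. Assume that $y_h$ is uniformly bounded and vanishes outside $M_{3r}$, and
that $x_h$ is uniformly bounded on $M_r$.

Then, along a subsequence, the restrictions of $x_h$ to the corners and to the centres converge
locally uniformly on $M\setminus(Z\cup P)$ to continuous functions $f_1$ and $f_{-1}$. The
functions $f^\pm:=f_1\pm f_{-1}$ are bounded near $Z$, and they are $O(|z-p|^{-1})$ near each
$p\in P$. On any open set on which $y_h\to0$ uniformly, both $f^+$ and $jf^-$ are annihilated by
$\db+\beta$.
\end{lemma}

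\begin{proof}
Let $q\in Z$. On $B_{2r}(q)$ we have $A_h=0$ and $K_0x_h=0$. By the face condition, $K_0^*K_0$ is
the direct sum of the graph Laplacians on the corners and on the centres. This also holds at $q$
itself. By the maximum principle, $|x_h|$ is bounded on $B_r(q)$ by its maximum on $M_r$.

Let $p\in P$. Take a smooth cut-off function $\chi$ with $\chi=1$ on $B_{3r/2}(p)$ and support in
$B_{2r}(p)$. Then $K(\chi x_h)=O(h)$, except at the two deleted vertices. These have opposite
values of $\eta$. The sum of $K(\chi x_h)$ over all white vertices with a given value of $\eta$ is
zero, because each black vertex enters twice with opposite coefficients. So the two exceptional
values are $O(1/h)$. Now $\chi x_h=CK(\chi x_h)$ and \eqref{coupling} give
$|x_h(b)|\le\mathrm{const}/(|b-p|+h)$ on $B_r(p)$.

Thus $x_h$ is locally uniformly bounded on $M\setminus P$. Let $\chi$ now be supported in a small
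disc that avoids $Z\cup P$. There $K_{A_h}=K+O(h)$, so $K(\chi x_h)=O(h)$. The subsequence exists
by \eqref{holder} and the Arzel\`a--Ascoli theorem.

Finally, sum $K_{A_h}x_h/2h$ against a test function over the white vertices with a given value
of $\eta$. Where $y_h\to0$, summation by parts shows that, with $\nabla=d+A$,
\[
  \nabla_xf_1+i\nabla_yf_{-1}=0,\qquad\nabla_xf_{-1}+i\nabla_yf_1=0
\]
in the sense of distributions. Hence $(\nabla_x\pm i\nabla_y)f^\pm=0$. The map $j$ is antilinear
and commutes with $\nabla$, and the last claim follows.
\end{proof}

\begin{lemma}\label{apriori}
For small $h$ and all $A\in\cK$ the matrix $K_A$ is invertible. If $K_Ax=h\,y$ and $y$ vanishes
outside $M_{3r}$, then $\max_{M_r}|x|\le\mathrm{const}\cdot\max|y|$.
\end{lemma}

\begin{proof}
If the estimate fails, we find a sequence as in Lemma~\ref{compact} with $\max_{M_r}|x_h|=1$ and
$y_h\to0$. Then $f^+$ or $jf^-$ is a non-zero solution of $(\db+\beta)f=0$. Its singularities on
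$Z$ are removable, and it has at most simple poles on $P$. This contradicts $\Phi(A)\ne0$.

If $K_Ax=0$, the estimate gives $x=0$ on $M_r$. The first two paragraphs of the previous proof
then give $x=0$ on the discs.
\end{proof}

In the next lemma $G$ and $R$ are as in Theorem~\ref{quillen}\,(b), for $L=\mathcal O(P)$. We use
the flat coordinate $z$ and trivialize $L$ by the section $1$.

\begin{lemma}\label{expansion}
Uniformly for $A\in\cK$, for white vertices $w\in M_{7r/2}$ and for $b=w+\xi h$,
\[
  K_A^{-1}(b,w)=C(b,w)\,T(b,w)+\frac h2\Big(R(w)+\xi^2\,jR(w)j^{-1}\Big)+o(h).
\]
\end{lemma}

\begin{proof}
By compactness it suffices to consider sequences $h\to0$ along which $A$ converges, $w\to w_0$,
and $\xi$ and $\eta(w)$ are constant. Let $\chi$ be a smooth cut-off function which equals $1$
near $0$ and has support in $B_{r/4}(0)$. For black vertices $b$ put
\[
  Q(b):=\chi(b-w)\,C(b,w)\,T(b,w).
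\]
Let $w'$ be a white neighbour of $b$. The triangle $w,b,w'$ has area $O(h|w'-w|)$, so
\[
  T(w',b)\,T(b,w)=T(w',w)+O(h|w'-w|).
\]
Together with $|C(b,w)|\le\mathrm{const}\cdot h/|b-w|$ this gives $K_AQ=\delta_w\,\mathrm{Id}+O(h^2)$.
The error vanishes outside $M_{3r}$. Hence
\[
  K_A^{-1}(\cdot,w)=Q+h\,x_h,\qquad K_Ax_h=O(h).
\]
By Lemma~\ref{apriori} we can apply Lemma~\ref{compact} to the columns of $x_h$. Let $x^\pm$ be
the sum and the difference of the two limits along a subsequence. They are continuous at $w_0$.

By \eqref{coupling}, $h^{-1}K_A^{-1}(\cdot,w)$ converges away from $w_0$. The sum and the
difference of its two limits are
\[
  f^+=\frac{\chi(z-w_0)\,T(z,w_0)}{\pi(z-w_0)}+x^+,\qquad
  f^-=\eta(w)\,\frac{\chi(z-w_0)\,T(z,w_0)}{\pi(\bar z-\bar w_0)}+x^- .
\]
As in Lemma~\ref{compact}, both $f^+$ and $\eta(w)\,j^{-1}f^-j$ are annihilated by $\db+\beta$
away from $w_0$, and they have at most simple poles on $P$. Near $w_0$ they differ from
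$G(\cdot,w_0)$ by a bounded function. Since $\Phi(A)\neq0$, both are equal to $G(\cdot,w_0)$.
Therefore
\[
  x^+(w_0)=R(w_0),\qquad x^-(w_0)=\eta(w)\,jR(w_0)j^{-1}.
\]
For $b=w+\xi h$ we have $x_h(b)\to\frac12\big(x^+(w_0)+\eta(b)\,x^-(w_0)\big)$, and
$\eta(b)\eta(w)=\xi^2$. The limit does not depend on the subsequence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{limit}]
For small $h$ the real number $\cD_h(A_s)$ does not vanish along the path. With $b=w+\xi h$ we
have
\[
  \frac d{ds}\log|\cD_h(A_s)|=\sum_w\sum_{\xi^4=1}\xi\,\tr\big(\dot T(w,b)\,K_{A_s}^{-1}(b,w)\big).
\]
Only vertices $w\in M_{7r/2}$ contribute, so we can insert Lemma~\ref{expansion}. The leading
term drops out, because $\det T=1$ implies $\tr(\dot T(w,b)T(b,w))=0$. Moreover,
\[
  \xi\,\dot T(w,b)=h\,\big(\dot\alpha+\xi^2j\dot\alpha j^{-1}\big)(w)+O(h^2).
\]
The inner sum is therefore $4h^2\re\tr(\dot\alpha R)(w)+o(h^2)$. There is one white vertex per
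area $2h^2$. So the derivative converges, uniformly in $s$, to
$2\re\int\tr(\dot\alpha R)\,dx\,dy$. By Theorem~\ref{quillen}\,(b) this equals
$\frac d{ds}\log\Phi(A_s)$, and we integrate over $s$.
\end{proof}

\section{An inequality for determinants}\label{inequality}

We return to an arbitrary surface $(M,g)$ of genus $\ga\ge1$.

\begin{theorem}\label{detineq}
Every $\beta\in\cB_Z$ satisfies
\begin{equation}\label{dia}
  \sum_\si\Det(\beta,\si)\le\sum_\si\Det(0,\si).
\end{equation}
Equivalently, $\|s(\beta)\|^2\le e^{\|\beta\|^2}$.
\end{theorem}

\begin{proof}
The equivalence follows from Proposition~\ref{thetamap}\,(d).

Assume first that $(M,\omega)$ is square-tiled. We choose $P$ in the open set where $\beta$
vanishes, and such that $\Det(0,a_P+\ep)\ne0$ for all $\ep\neq0$. For $\ga=1$ the set $P$ is
empty and the condition holds. For $\ga\ge2$ the point $a_P$ runs through the theta divisor.
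This divisor is irreducible and is not preserved by any non-trivial translation. So the condition
excludes only a proper analytic subset of $M^{\ga-1}$, and $P$ can be chosen.

Now $\Phi(0^\ep)\ne0$ for $\ep\ne0$. For $\ep=0$ both $\Phi(0)$ and $\cD_h(0)$ vanish, because the
constants lie in the kernel. Fix $\ep_0\ne0$. For small $h$ the numbers $\cD_h(0^\ep)$, $\ep\ne0$,
have a common sign by Proposition~\ref{limit}. It is positive by Proposition~\ref{discrete}.

Suppose that $\Phi(A^\ep)\neq0$ for all $\ep$. We divide the inequality of
Proposition~\ref{discrete} by $\cD_h(0^{\ep_0})$ and let $h\to0$. This gives
\begin{equation}\label{atP}
  \sum_\ep\Det(\beta,a_P+\ep)\le\sum_\ep\Det(0,a_P+\ep).
\end{equation}
The assumption on $A$ can be removed. On the complex span of $\beta$ and $0^{\ep_0}$ none of the
holomorphic functions $F(\cdot,a_P+\ep)$ vanishes identically. So the assumption holds on a dense
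subset of this span, and \eqref{atP} follows by continuity. The right hand side of \eqref{atP} is
positive, and Proposition~\ref{thetamap}\,(d) yields $\|s(\beta)\|^2\le e^{\|\beta\|^2}$.

Now let $(M,\omega)$ be arbitrary. The relative periods are local coordinates on each stratum of
holomorphic 1-forms, and forms with relative periods in $\mathbb Q+i\mathbb Q$ are square-tiled
after rescaling \cite{Zor}. Hence there are metrics $g_n\to g$ in $C^\infty$ and
$g_n$-holomorphic forms $\omega_n\to\omega$ which are square-tiled after rescaling. We keep the
connection $A$ fixed. For large $n$ it vanishes near the zeros of $\omega_n$, so \eqref{dia} holds
for $g_n$. Each term in \eqref{dia} is the squared Quillen norm of the determinant of a twisted
chiral Dirac operator. It depends continuously on the metric \cite{BF}, and we let $n\to\infty$.
\end{proof}

\section{Proof of the main results}\label{proofs}

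The next lemma is a form of Julia's boundary Schwarz lemma.

\begin{lemma}\label{julia}
Let $t>0$ and let $u:\C\to V$ be holomorphic, with
\[
  \|u(0)\|=1,\qquad u'(0)=0,\qquad\|u(z)\|^2\le e^{t|z|^2}.
\]
If $v$ is a unit vector orthogonal to $u(1)$, then $|\langle u(0),v\rangle|^2\le t$. In the case
of equality, $t=1$ and $u(z)=(1-z)e^z\,u(0)$.
\end{lemma}

\begin{proof}
Put $u_0:=u(0)$ and define an entire map $q$ by $e^{-tz}u(z)=u_0-z\,q(z)$. Then $q(0)=tu_0$, so
$\langle q,u_0\rangle=t+z\,n(z)$ with an entire function $n$.

On the circle $|z-1|=1$ we have $|z|^2=2\re z$, and therefore $\|u_0-zq\|\le1$. For $z\ne0$ this
means
\[
  \|q\|^2\le2\re\frac{\langle q,u_0\rangle}{\bar z}=t+2\re\big((z-1)\,n(z)\big),
\]
where we used $1/z+1/\bar z=1$. The last term has mean zero on the circle. Thus the mean of
$\|q\|^2$ is at most $t$, and
\[
  |\langle u_0,v\rangle|^2=|\langle q(1),v\rangle|^2\le\|q(1)\|^2\le t .
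\]
Equality forces $q$ to be constant. Then $q=tu_0$ and $t^2=t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{single}]
We may assume $\rho(\si)>0$, so that $\mu_1>0$. Let $t$, $\beta$ and $\beta_n$ be as in
Lemma~\ref{beta}, and put $u_n(z):=s(z\beta_n)$. Theorem~\ref{detineq} gives
$\|u_n(z)\|^2\le\exp(\|\beta_n\|^2|z|^2)$. So a subsequence converges locally uniformly to an
entire map $u$. By Proposition~\ref{thetamap}\,(a) and (b), $u$ and $v_\si$ satisfy the
hypotheses of Lemma~\ref{julia}. Hence
\[
  \rho(\si)=|\langle s(0),v_\si\rangle|^2\le t=\frac{\mu_1\Area_g}{4\pi}.
\]

Suppose that equality holds. Then $t=1$ and $u(z)=(1-z)e^zs(0)$. Let $\vartheta(a)\neq0$. By
Hurwitz's theorem $\langle u_n,v_a\rangle$ has a zero $z_n\to1$, so $\db_S+z_n\beta_n+a$ is not
invertible. The non-invertible operators $W^{1,4}\to L^4$ form a closed set. Hence
$\db_S+\beta+a$ has a kernel, first for these $a$ and then for all $a$.

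As $\beta$ is bounded, $\db+\beta$ has local frames of solutions of class $W^{1,4}$. They make
$M\times\C^2$ a holomorphic bundle $E$ of degree zero. We have shown that $H^0(E\otimes L)\ne0$
for every line bundle $L$ of degree $\ga-1$. By a theorem of Raynaud \cite{Ray}, a semistable
bundle of rank two and degree zero never has this property. So $E$ has a holomorphic line
subbundle $N$ of positive degree. If $\nu$ is a local unit section of $N$, then
$\langle\partial_{\bar z}\nu+\alpha\nu,j\nu\rangle=0$. The Chern--Weil formula gives
\[
  1\le\deg N=\frac1\pi\int_M\Big(|\langle\partial_{\bar z}\nu,j\nu\rangle|^2
  -|\langle\partial_z\nu,j\nu\rangle|^2\Big)dx\,dy\le\|\beta\|^2\le1 .
\]
Thus $\deg N=1$ and $\langle\partial_z\nu,j\nu\rangle=0$. So $[\nu]:M\to\C P^1$ is an
antiholomorphic map with one sheet. This is impossible for $\ga\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sum}]
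Since $\sum_\si\rho(\si)=2^\ga$, the inequality follows from Theorem~\ref{single}, and it is
strict for $\ga\ge1$. It remains to show that the constant is optimal.

Remove $2\ga$ discs of radius $\delta$ from the unit sphere. Join the boundary circles in pairs
by flat cylinders of length $\delta^{-1/2}$, and smooth the metric near the seams. This can be
done so that the area tends to $4\pi$ as $\delta\to0$.

Suppose that $\si$ admits a parallel spinor on one of the cylinders. We multiply this spinor by a
function of the height that vanishes near both ends. The Rayleigh quotient gives
$\mu_1=O(\delta)$.

There remain $2^\ga$ spin structures. On the sphere with the discs removed, each of them agrees
with the spin structure of $S^2$. Take an eigenspinor of $S^2$ with eigenvalue $1$. Multiply it
by a logarithmic cut-off function $\chi$ which vanishes near the discs and satisfies
$\|d\chi\|_{L^2}\to0$ and $\chi\to1$ in $L^2$. This gives $\mu_1\le1+o(1)$. Hence the sum in the
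theorem is at most $2^\ga\cdot4\pi+o(1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{double}]
For $c\in\Z_2^\ga$ let $\Theta_c$ be the theta constant with characteristic $[c,0]$ and period
matrix $2\tau$. The addition formula reads
$\theta[a,b]^2=\pm\sum_c(-1)^{b\cdot c}\,\Theta_c\Theta_{c+a}$. By Parseval's identity on
$\Z_2^\ga$,
\[
  \sum_{a,b}|\theta[a,b]|^4=2^\ga\Big(\sum_c|\Theta_c|^2\Big)^2,\qquad\text{so}\qquad
  \rho(\si_0)=\frac{|\sum_c\Theta_c^2|^2}{(\sum_c|\Theta_c|^2)^2}.
\]
If $\tau$ is purely imaginary, all $\Theta_c$ are real and $\rho(\si_0)=1$. The claim now follows
from Theorem~\ref{single} and the bound $\CL\le4\pi$ of \cite{AGHM}.

On the double of a planar domain, take $\ga$ of the boundary circles as $a$-cycles. As $b$-cycles
take the doubles of disjoint arcs joining them to the remaining circle. The antiholomorphic
involution fixes the $a$-cycles and reverses the $b$-cycles. Hence $\bar\tau=-\tau$.
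\end{proof}

\begin{proof}[Proof of Theorem~\ref{poly}]
Put $t:=c/(4(3\ga+1))$. Let $\si$ satisfy $\rho(\si)>0$ and $\CL([g],\si)<4\pi t$. The operator
$\db$ on $S_\si$ and the norm on $\cB$ depend only on the conformal class. So Lemma~\ref{beta},
applied to a suitable metric in the class, gives $\beta\in\cB_Z$ with $\|\beta\|^2\le t$ and
$\langle s(\beta),v_\si\rangle=0$.

Write $s(z\beta)=s(0)+\sum_{k\ge2}s_kz^k$. Theorem~\ref{detineq} and Cauchy's estimate on the
circle $|z|^2=k/t$ give $\|s_k\|^2\le(et/k)^k$. Let $\Pi_k$ be the orthogonal projection onto
$V_k$. Since $s_k\in V_k$ and $\sum_{k\ge2}2^{1-k}=1$, the Cauchy--Schwarz inequality yields
\[
  \rho(\si)=\Big|\sum_{k\ge2}\langle s_k,v_\si\rangle\Big|^2
  \le\sum_{k\ge2}2^{k-1}\Big(\frac{et}k\Big)^k\|\Pi_kv_\si\|^2 .
\]
The spaces $V_k$ do not depend on $\si$. Proposition~\ref{thetamap}\,(c), applied to an
orthonormal basis of $V_k$, shows that
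\[
  \sum_{\text{all }\si}\|\Pi_kv_\si\|^2=2^\ga\dim V_k\le2^\ga(3\ga+1)^k .
\]
Therefore the probability in question is at most
\[
  \frac12\sum_{k\ge2}\Big(\frac{ec}{2k}\Big)^k
  \le\frac{c^2}2\Big(\frac{e^2}{16}+\sum_{k\ge3}\Big(\frac e6\Big)^k\Big)<\frac{c^2}2 .
  \qedhere
\]
\end{proof}

\section{An application to the Willmore functional}\label{willmore}

Let $\Gamma$ be a discrete group of translations of $\R^3$, and let $X:M\to\R^3/\Gamma$ be an
immersion with mean curvature $H$. It induces a metric and a spin structure $\si_X$ on $M$. A
parallel spinor restricts to a spinor $\psi$ with $|\psi|=1$ and $|D\psi|=|H|$. Hence
$\int_MH^2\ge\mu_1\Area$, see \cite{Bar98}. Theorem~\ref{single} turns this into a bound that
involves only the spin-conformal class.

\begin{corollary}
Every immersion $X:M\to\R^3/\Gamma$ satisfies
\[
  \int_MH^2\ \ge\ 4\pi\rho(\si_X).
\]
\end{corollary}

For $\Gamma=\{0\}$ this is weaker than the classical bound $4\pi$. It is of interest for periodic
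surfaces, whose Willmore functional can be zero. For example, a periodic surface in one of the
spin-conformal classes of Corollary~\ref{double} has Willmore functional greater than $4\pi$.

\end{document}
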